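\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{conj}{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\numberwithin{equation}{section}

\begin{document}

\title[Relatively free metanilpotent groups]{Residual finiteness of relatively free metanilpotent groups and Hall's conjecture on marginal subgroups}
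\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a finitely generated relatively free group with a metanilpotent subgroup of finite index.
We prove that $G$ is residually finite and satisfies the maximal condition on fully invariant subgroups.
Thus every variety of metanilpotent groups is generated by its finite groups, and its laws are decidable if it is finitely based.
Also, for every $n$, the $n$-variable laws of a linear group follow from finitely many of its laws.
As a further application, P.\ Hall's conjecture on marginal subgroups holds for all words in virtually metanilpotent groups: if the marginal subgroup has finite index $m$, then the order of the verbal subgroup divides a power of $m$.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $F$ be a free group of finite rank $n$.
A subgroup $V$ of $F$ is {\em fully invariant} if every endomorphism of $F$ maps $V$ into itself, and then $F/V$ is called a {\em relatively free} group.
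These are the free groups of rank $n$ of the varieties of groups, with $V$ consisting of the $n$-variable laws of the variety.
A variety is generated by its finite groups exactly when its free groups of finite rank are residually finite.
We refer to Hanna Neumann's book \cite{Ne} for the general theory.

Which relatively free groups are residually finite, and which satisfy the maximal condition on fully invariant subgroups, are two classical problems of this theory.
For soluble groups, positive answers are known in the following cases:
\begin{enumerate}
\item
Free polynilpotent groups are residually finite.
(Gruenberg \cite{Gr}.)
\item
All finitely generated abelian-by-nilpotent groups are residually finite and satisfy the maximal condition on normal subgroups.
(P.\ Hall \cite{Ha1,Ha2}.)
\item
Free metabelian groups satisfy the maximal condition on fully invariant subgroups, even in infinite rank.
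(Cohen \cite{Co}.)
So do all relatively free groups with nilpotent derived subgroup.
(Krasil'nikov \cite{Kr}.)
\end{enumerate}
In the opposite direction, Kleiman \cite{Kl} constructed soluble relatively free groups that are not residually finite, and a finitely based soluble variety whose laws are undecidable.

The natural class containing both (ii) and (iii) is that of {\em metanilpotent} groups, i.e.\ extensions of one nilpotent group by another.
Neither result extends to it.
Hall showed that both assertions in (ii) fail for centre-by-metabelian groups, and Vaughan-Lee \cite{VL} found uncountably many metanilpotent varieties.
This leaves the two problems for relatively free metanilpotent groups of finite rank, where to our knowledge they have remained open.
We solve both of them, and we allow a finite extension.

\begin{thmA}
Every finitely generated relatively free group that is virtually metanilpotent is residually finite.
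\end{thmA}

\begin{thmB}
Every finitely generated relatively free group that is virtually metanilpotent satisfies the maximal condition on fully invariant subgroups.
\end{thmB}

Write $\fN_c$ for the variety of nilpotent groups of class at most $c$.

\begin{corC}
Let $\fV$ be a subvariety of $\fN_c\fN_c\fL$, where $\fL$ is a locally finite variety.
\begin{enumerate}
\item
$\fV$ is generated by its finite groups.
\item
For every $n$, the $n$-variable laws of $\fV$ follow from finitely many laws of $\fV$.
\item
Every free group of finite rank of $\fV$ has soluble word problem.
If $\fV$ is finitely based, there is an algorithm that decides whether a word is a law of $\fV$.
\end{enumerate}
\end{corC}

By theorems of Platonov and Mal'cev (see \cite[Theorems 10.15 and 3.6]{We}), a linear group satisfying a non-trivial law is nilpotent-by-abelian-by-finite.
Hence Corollary C covers every proper variety generated by a linear group, and in particular by a polycyclic group.
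Yue \cite{Yu} has recently answered two questions of Shmel'kin by constructing a polycyclic subgroup of $\mathrm{GL}_{20}(\Z)$ without a finite basis of laws.
The laws of that group do not follow from those in any bounded number of variables.
By (ii), there is no other way for a linear group to lack a finite basis.

Our second application concerns word values.
For a word $w=w(x_1,\ldots,x_r)$ and a group $G$, let $w(G)$ be the subgroup generated by the values of $w$.
The {\em marginal subgroup} $w^*(G)$ consists of all $a\in G$ such that
\[
w(g_1,\ldots,g_ia,\ldots,g_r)=w(g_1,\ldots,g_i,\ldots,g_r)
\]
for all $i$ and all $g_1,\ldots,g_r\in G$.
With Schur's Theorem as a model, Hall conjectured that if $|G:w^*(G)|=m$ is finite, then $w(G)$ is finite of order dividing a power of $m$; see \cite[Section 4.2]{Ro} and \cite[Section 1.4]{Se}.
Turner-Smith \cite{TS} dealt with groups all of whose quotients are residually finite, a hypothesis that metanilpotent groups need not satisfy.
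Kleiman \cite{Kl} showed that the divisibility assertion is false in general.

\begin{corD}
Let $w$ be a word, and let $G$ be a group whose finitely generated subgroups are virtually metanilpotent.
If $w^*(G)$ has finite index $m$ in $G$, then $w(G)$ is finite and its order divides a power of $m$.
\end{corD}

To prove Theorems A and B, we write $Q=F/R$ for the virtually nilpotent top of the group and study the tensor powers of the relation module $R/R'$.
These need not be finitely generated as $Q$-modules, which is the source of Hall's examples.
We show that they are Noetherian under the endomorphisms of $F$ that induce the identity on $Q$ (Theorem \ref{relation}).
The use of endomorphisms as additional operators goes back to \cite{Co,Kr}, where the rings involved are commutative.
Here they are not, and at small primes the homogeneous components of an operator cannot be separated by interpolation.
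We deal with these two difficulties first for free modules (Theorem \ref{free}).
Then, following Hall \cite{Ha2}, we use central elements of the group ring to lower the Hirsch length of $Q$.

Only this last step requires $Q$ to be virtually nilpotent rather than polycyclic, and we expect the following to be true.

\begin{conj}
Corollary D holds for all nilpotent-by-polycyclic groups.
\end{conj}

\section{\bf Preliminaries and free modules}

All tensor products are over $\Z$.
A map between abelian groups is {\em polynomial of degree at most $e$} if all its $(e+1)$-fold differences vanish.
Apart from standard commutative algebra, we need two facts about modules.
\begin{enumerate}
\item[(F1)]
If $Q$ is polycyclic-by-finite, then $\Z Q$ is Noetherian \cite{Ha1} and its simple modules are finite \cite{Ha2,Rs}.
\item[(F2)]
Suppose that a ring $\mathcal{S}$ is generated, as a module over a subring $\cR$, by finitely many elements that centralize $\cR$.
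Then every Noetherian $\mathcal{S}$-module is Noetherian over $\cR$ \cite{FJ}.
\end{enumerate}
We also use the following well-known form of the Artin--Rees Lemma.

\begin{lem}
\label{AR}
Let $Y$ be a Noetherian module over a ring $\cR$, and let $X$ be a submodule.
Let $\fa$ be an ideal of a commutative Noetherian ring that acts on $Y$ through central elements of $\cR$.
\begin{enumerate}
\item
If $X$ is essential in $Y$ and $\fa X=0$, then $\fa^NY=0$ for some $N$.
\item
In general, $X\cap \fa^NY\subseteq \fa X$ for some $N$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), take $a\in\fa$ and choose $N\ge 1$ with $\ker a^N=\ker a^{N+1}$ on $Y$.
Then $a^NY\cap X=0$, and so $a^NY=0$.
This suffices, since $\fa$ is finitely generated.
For (ii), choose a submodule $Y_0$ maximal subject to $Y_0\cap X=\fa X$, and apply (i) to $Y/Y_0$.
\end{proof}

Fix $j\ge 1$ and put $J=\{1,\ldots,j\}$.
A {\em weight} is a tuple $\nu=(\nu_1,\ldots,\nu_j)$ of positive integers, and we set $\nu(S)=\sum_{l\in S}\nu_l$ for $S\subseteq J$.
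The next lemma will allow us to separate homogeneous components once the tensor factors have been given suitable weights.
Large finite fields are used in a similar way to compare ordinary and strict polynomial functors in \cite{FFSS}.

\begin{lem}
\label{weights}
There is a commutative ring $K\ne 0$, free of finite rank over $\Z$, with the following property.
Given ring homomorphisms $\chi_1,\ldots,\chi_j$ from $K$ to a finite field, there are a weight $\nu$ and an element $\xi\in K$ such that
\[
\prod_{l\in S}\chi_l(\xi)\ne \prod_{l\in S'}\chi_l(\xi)
\qquad\text{whenever $\nu(S)\ne\nu(S')$.}
\]
\end{lem}

\begin{proof}
Choose $f$ with $2^{f/j}>j+1$, and a monic polynomial $g\in\Z[x]$ of degree $f$ that is irreducible modulo every prime $p\le j+1$.
Set $K=\Z[x]/(g)$, and let $p$ be the characteristic of the given field.
If $p>j+1$, take all $\nu_l=1$ and let $\xi\in\Z$ be a primitive root modulo $p$.

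Otherwise $K/pK$ is the field of order $p^f$.
Hence $\chi_l=\chi^{p^{a_l}}$ for a single homomorphism $\chi$ and some residues $a_l$ modulo $f$.
These residues cut the cycle $\Z/f\Z$ into at most $j$ arcs, one of which has length at least $f/j$.
After changing $\chi$, we may thus assume that $0\le a_l\le f-f/j$ for all $l$.
Put $\nu_l=p^{a_l}$, so that $\nu(J)\le jp^{f-f/j}<p^f-1$, and let $\xi$ generate the multiplicative group of $K/pK$.
The product over $S$ is then $\chi(\xi)^{\nu(S)}$, which determines $\nu(S)$.
\end{proof}

For the rest of this section, let $K$ be this ring, let $C=K^{\otimes j}$, and let $W$ be a Noetherian module over a ring $\cR$.
For a group $Q$, put
\[
Y(Q)=(KQ)^{\otimes j}\otimes W.
\]
We call a subgroup of $Y(Q)$ {\em admissible} if it is invariant under $C$, under $\cR$, and under right multiplication by $y^{\otimes j}$ for all $y\in KQ$.

Given a weight $\nu$, the {\em type} of a map $\phi:J\to\{1,\ldots,s\}$ is the tuple $(\nu(\phi^{-1}(1)),\ldots,\nu(\phi^{-1}(s)))$.
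For $y_1,\ldots,y_s\in KQ$ and a type $d$, we define
\[
y_\phi=y_{\phi(1)}\otimes\cdots\otimes y_{\phi(j)}
\qquad\text{and}\qquad
\langle y_1,\ldots,y_s\rangle_d=\sum_{\text{$\phi$ of type $d$}}y_\phi.
\]
An admissible subgroup is {\em $\nu$-admissible} if it is also invariant under right multiplication by all the elements $\langle y_1,\ldots,y_s\rangle_d$ with $s\le j$.

\begin{lem}
\label{reduce}
If the $\nu$-admissible subgroups of $Y(Q)$ satisfy the maximal condition for every weight $\nu$, then so do the admissible subgroups.
\end{lem}

\begin{proof}
For $\xi_1,\ldots,\xi_s\in K$ we have
\begin{equation}
\label{expand}
(\xi_1y_1+\cdots+\xi_sy_s)^{\otimes j}=\sum_\phi \xi_\phi\, y_\phi,
\end{equation}
where $\xi_\phi\in C$.
The $C$-span $\mathcal{B}$ of the tuples $(\xi_\phi)_\phi$ is a unital subalgebra of $\prod_\phi C$.

Let $\fm$ be a maximal ideal of $C$.
The $j$ tensor factors give homomorphisms $K\to C/\fm$, for which we choose $\nu$ and $\xi$ as in Lemma \ref{weights}.
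If $\phi$ and $\psi$ have different types, then taking one $\xi_b$ equal to $\xi$ and the others equal to $1$ gives an element of $\mathcal{B}$ whose entries at $\phi$ and $\psi$ differ modulo $\fm$.
So the localization $\mathcal{B}_\fm$ has an element with entry $1$ at $\phi$ and $0$ at $\psi$.
Multiplying these together, we get $e_\phi\in\mathcal{B}_\fm$ with entry $1$ at $\phi$ and $0$ at all maps of other types.
Then $1-\prod_\phi(1-e_\phi)$, where $\phi$ runs over the maps of type $d$, is the characteristic function of that type.
We clear denominators for all $s\le j$ and all $d$.
By \eqref{expand}, there is $a\in C\smallsetminus\fm$ such that all the operators $a\langle y_1,\ldots,y_s\rangle_d$ preserve every admissible subgroup $X$.
Consequently
\[
X^{(a)}=\{u\in Y(Q)\mid \text{$a^Nu\in X$ for some $N$}\}
\]
is $\nu$-admissible.

As $\fm$ varies, finitely many of these elements $a$ generate the unit ideal of $C$.
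Every admissible $X$ is the intersection of the corresponding subgroups $X^{(a)}$, and the result follows.
\end{proof}

Next we adapt the proof of Hilbert's Basis Theorem.

\begin{lem}
\label{basis}
If $Q$ is poly-(infinite cyclic), then the admissible subgroups of $Y(Q)$ satisfy the maximal condition.
\end{lem}

\begin{proof}
If $Q=1$, then $Y(Q)$ is a finite direct sum of copies of $W$.
So let $Q=Q_1\rtimes\langle t\rangle$, where $t$ has infinite order and the result holds for $Q_1$.
By Lemma \ref{reduce}, it is enough to rule out a strictly ascending chain $X_0<X_1<\cdots$ of $\nu$-admissible subgroups for a fixed weight $\nu$.

For $\alpha\in\Z^j$, put $t^\alpha=t^{\alpha_1}\otimes\cdots\otimes t^{\alpha_j}$.
Every $u\in Y(Q)$ is uniquely of the form $\sum_\alpha u_\alpha t^\alpha$ with $u_\alpha\in Y(Q_1)$.
Call $u$ {\em positive} if all the exponents that occur have non-negative entries.
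For such an $\alpha$, let $\lambda(\alpha)$ be the vector of length $N=\nu(J)$ obtained by repeating each $\alpha_l$ exactly $\nu_l$ times and sorting in non-increasing order.
We well-order these vectors lexicographically.
Then
\begin{equation}
\label{sorted}
\lambda(\alpha+\beta)\le\lambda(\alpha)+\lambda(\beta),
\end{equation}
as one sees by comparing partial sums.
Equality holds if and only if $\alpha_l>\alpha_{l'}$ always implies $\beta_l\ge\beta_{l'}$; for the necessity, compare sums of squares and use the rearrangement inequality.
The {\em degree} of a positive element $u\ne 0$ is the largest $\lambda(\alpha)$ with $u_\alpha\ne 0$.

Since admissible subgroups are invariant under $(t^{\pm 1})^{\otimes j}$, the set $X_i\smallsetminus X_{i-1}$ contains positive elements.
Choose one, say $u_i$, of least degree $\lambda_i$.
Put $\lambda_i(N+1)=0$.
After restricting $i$ to an infinite set of indices, we may assume that each gap $\lambda_i(a)-\lambda_i(a+1)$, with $1\le a\le N$, is either constant, or positive and strictly increasing with $i$.
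The increasing gaps with $a<N$ cut $\{1,\ldots,N\}$ into consecutive blocks of sizes $d_1,\ldots,d_s$, where $s\le j$.
Let $d=(d_1,\ldots,d_s)$, and let $m_{i,b}$ be the least entry of $\lambda_i$ in the $b$th block.
For $i<k$, the differences $\beta_b=m_{k,b}-m_{i,b}$ satisfy $\beta_1>\cdots>\beta_s\ge 0$, and $\lambda_k-\lambda_i$ is equal to $\beta_b$ throughout the $b$th block.

If $\lambda(\alpha)=\lambda_i$, let $\phi(l)$ be the block in which the value $\alpha_l$ occurs, and write
\[
\alpha_l=m_{i,\phi(l)}+\eta_l.
\]
Then $\phi$ has type $d$, and the finite set $\Sigma$ of pairs $(\phi,\eta)$ that arise in this way does not depend on $i$.
For a positive element $u$ of degree at most $\lambda_i$, let $\ell_i(u)\in Y(Q_1)^\Sigma$ be the tuple of its coefficients at these exponents.

Let $C$ and $\cR$ act componentwise on $Y(Q_1)^\Sigma$, and let $y\in KQ_1$ act on the component $(\phi,\eta)$ as right multiplication by $t^\eta y^{\otimes j}t^{-\eta}$.
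Conjugation by $t^\eta$ identifies this component with $Y(Q_1)$ and its usual operators, so $Y(Q_1)^\Sigma$ is Noetherian.
Hence some $\ell_k(u_k)$ is a finite sum of terms $\rho\,\ell_i(u_i)\cdot y$, with $i<k$, $\rho\in C\otimes\cR$ and $y\in KQ_1$.
For each of these terms, put
\[
v=\rho\,u_i\,\langle y_1,\ldots,y_s\rangle_d,
\qquad\text{where $y_b=t^{-m_{i,b}}\,y\,t^{m_{k,b}}\in (KQ_1)t^{\beta_b}$.}
\]
This is a positive element of $X_i$.
Its exponents have the form $\alpha+\beta_\psi$, where $\lambda(\alpha)\le\lambda_i$, the map $\psi$ has type $d$, and $\beta_\psi=(\beta_{\psi(1)},\ldots,\beta_{\psi(j)})$.
Since $\lambda(\beta_\psi)=\lambda_k-\lambda_i$, we get $\lambda(\alpha+\beta_\psi)\le\lambda_k$ from \eqref{sorted}.

Suppose that equality holds.
Then $\alpha$ corresponds to some $(\phi,\eta)\in\Sigma$, and $\phi(l)<\phi(l')$ implies $\psi(l)\le\psi(l')$.
So for every $b$, one of the sets $\{l\mid\phi(l)\le b\}$ and $\{l\mid\psi(l)\le b\}$ contains the other.
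They have the same weight, and therefore $\psi=\phi$.
Now
\[
t^{m_{i,b}+\eta_l}\,y_b=(t^{\eta_l}\,y\,t^{-\eta_l})\,t^{m_{k,b}+\eta_l},
\]
and it follows that $\ell_k(v)=\rho\,\ell_i(u_i)\cdot y$.
Subtracting all these elements $v$ from $u_k$, we obtain a positive element of $X_k\smallsetminus X_{k-1}$ of degree less than $\lambda_k$.
This is a contradiction.
\end{proof}

We can now remove the auxiliary ring $K$.
Over finitely generated commutative rings, the corresponding Noetherian property of polynomial functors is due to Djament and Touz\'e \cite{DT}.

\begin{thm}
\label{free}
Let $Q$ be polycyclic-by-finite, let $P$ be a free left $\Z Q$-module of finite rank, and let $W$ be a Noetherian $\cR$-module.
Then the maximal condition holds for the subgroups of $P^{\otimes j}\otimes W$ that are invariant under $\cR$ and under $h^{\otimes j}$ for all $h\in\End_{\Z Q}(P)$.
\end{thm}

\begin{proof}
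Let $Q_0$ be a poly-(infinite cyclic) subgroup of finite index in $Q$, and identify $P_K=K\otimes P$ with a direct sum of copies of $KQ$.
Then $P_K$ is a free right $KQ_0$-module of finite rank, and $P_K^{\otimes j}\otimes W$ is a finite direct sum of copies of $Y(Q_0)$.
Since $C$ has finite rank over $\Z$, Lemma \ref{basis} and (F2) show that this group is Noetherian under $\cR$ and the right multiplications by $y^{\otimes j}$, for $y\in KQ_0$.

Given an invariant subgroup $X$ of $P^{\otimes j}\otimes W$, let $X_K$ be the sum of the groups $h^{\otimes j}X$, for $h\in\Hom_{\Z Q}(P,P_K)$.
It is invariant under the above operators, because right multiplication by $y$ is a $\Z Q$-endomorphism of $P_K$.
Now $P$ is a direct summand of $P_K$, and a projection $P_K\to P$ maps $X_K$ onto $X$.
Thus $X_K$ determines $X$, and the result follows.
\end{proof}

\section{\bf Relation modules}

In this section, we prove Theorem B.
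Let $F$ be free on $x_1,\ldots,x_n$, and let $R$ be a normal subgroup of $F$ such that $Q=F/R$ is virtually nilpotent.
Fix a nilpotent normal subgroup $Q_0$ of finite index in $Q$, with upper central series $1=Z_0\le\cdots\le Z_\kappa=Q_0$.

Let $P$ be the free left $\Z Q$-module on $e_1,\ldots,e_n$.
The derivation $F\to P$ given by $x_i\mapsto e_i$ induces the Magnus embedding of $M=R/R'$ in $P$, and there is an exact sequence
\begin{equation}
\label{Magnus}
0\longrightarrow M\longrightarrow P\longrightarrow \Z Q\longrightarrow\Z\longrightarrow 0.
\end{equation}
We put
\[
\cT=\Hom_{\Z Q}(P,M)
\qquad\text{and}\qquad
\cE=1+\cT.
\]
Thus $\cT$ is a right ideal of $\End_{\Z Q}(P)$ and $\cE$ is a monoid.
For $r_1,\ldots,r_n\in R$, the endomorphism $x_i\mapsto r_ix_i$ of $F$ acts on $M$ as $1+T$, where $Te_i=r_iR'$.
Every element of $\cE$ arises in this way.
We say that a normal subgroup of $F$ is {\em stable} if it is invariant under all these endomorphisms.

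If $H\trianglelefteq Q$, let $P_H=P/(H-1)P$, and let $M_H$ be the image of $M$ in $P_H$.
Both are acted on by $\cT$ and $\cE$, and every $\Z Q$-homomorphism $P_H\to M_H$ is induced by an element of $\cT$.
The monoid $\cE$ acts diagonally on tensor products of such modules.
Applying \eqref{Magnus} to $Q/H$, we get an exact sequence
\begin{equation}
\label{cokernel}
0\longrightarrow H/H'\longrightarrow P_H/M_H\longrightarrow I(Q/H)\longrightarrow 0,
\end{equation}
where $I(\cdot)$ denotes the augmentation ideal.

In the next three lemmas, $H\le A\le Q_0$ are normal subgroups of $Q$ such that $[A,Q_0]\le H$.
The finite group $Q/Q_0$ acts on the commutative ring $\Z[A/H]$, and we denote by $\cZ$ the ring of invariants.
It is central in $\Z[Q/H]$.
By Noether's Theorem, $\cZ$ is a finitely generated ring and $\Z[A/H]$ is a finitely generated $\cZ$-module.
We set
\[
\fz_0=\cZ\cap I(A/H),
\qquad
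\fz=\fz_0^{\kappa+1},
\qquad
C=\cZ^{\otimes j}.
\]
For $\zeta\in\cZ$, let $\zeta^{(l)}\in C$ be the copy of $\zeta$ in the $l$th factor, and put $\zeta_S=\prod_{l\in S}\zeta^{(l)}$ for $S\subseteq J=\{1,\ldots,j\}$.
Let $C_0$ be the subring of $C$ generated by all $(1+\zeta)^{\otimes j}$ with $\zeta\in\fz$.

\begin{lem}
\label{central}
With this notation, the following hold:
\begin{enumerate}
\item
For every $\zeta\in\fz$, some $\pi_\zeta\in\cT$ acts on $M_H$ as multiplication by $\zeta$.
\item
$C$ is a finitely generated $C_0$-module, and $C_0$ is a finitely generated ring.
\end{enumerate}
\end{lem}

\begin{proof}
(i)
We work over $\Z[Q/H]$.
The ideal $\fz_0$ consists of central elements and annihilates $\Z$, so it annihilates $\Ext^1(I(Q/H),M_H)\cong\Ext^2(\Z,M_H)$.
Also, $\fz_0^\kappa$ annihilates $H/H'$.
By \eqref{cokernel}, $\zeta$ annihilates $\Ext^1(P_H/M_H,M_H)$.
Hence multiplication by $\zeta$ on $M_H$ extends to a homomorphism $P_H\to M_H$.

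(ii)
Define $f_1=1+x$ and $f_{i+1}=1+xf_1\cdots f_i$.
These polynomials are monic with constant term $1$, and no two of them have a common root in any field.
Let $z_1,\ldots,z_j$ be indeterminates and put $N_i=\prod_l f_i(z_l)$.
We claim that every $z_l$ is integral over $\Z[N_1,\ldots,N_j]$.
Otherwise there is a valuation $v$ of $\mathbb{Q}(z_1,\ldots,z_j)$ that is non-negative on this ring and negative at some $z_l$.
At most $j-1$ of the $z_l$ have $v(z_l)\ge 0$, and the residue of each of them is a root of at most one $f_i$.
So for some $i\le j$ we have $v(f_i(z_l))=0$ whenever $v(z_l)\ge 0$, while $v(f_i(z_l))<0$ whenever $v(z_l)<0$.
Then $v(N_i)<0$, a contradiction.

It follows that $\zeta^{(l)}$ is integral over $C_0$ for all $\zeta\in\fz$.
Since $\cZ=\Z+\fz_0$ and every element of $\fz_0$ has a power in $\fz$, the finitely generated ring $C$ is integral over $C_0$.
This gives the first assertion, and the second follows from the Artin--Tate Lemma.
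\end{proof}

Let us call an ideal of $\cZ$ {\em large} if it is a product of finitely many ideals, each of which is either maximal or equal to $\fz_0$.

\begin{lem}
\label{large}
Let $\fb$ be a large ideal.
Then there is a subgroup $H^*\trianglelefteq Q$ of finite index in $A$ such that $M_H/\fb M_H$ has a finite series of $\cE$-submodules, each factor of which is a quotient of $M_{H^*}$ or of the trivial module $\Z$.
\end{lem}

\begin{proof}
For $a\in A/H$, the element $a-1$ is a root of $\prod_{q\in Q/Q_0}(x-(a^q-1))$, whose non-leading coefficients lie in $\fz_0$.
So $\fz_0\Z[A/H]$ contains a power of $I(A/H)$.
On the other hand, a maximal ideal of $\cZ$ generates an ideal of finite index in $\Z[A/H]$.
Hence $\fb\Z[A/H]$ contains a power of $I(B)$, where $B=(A/H)^m$ for some $m\ge 1$.
Write $B=H^*/H$.
Since $B$ is finitely generated abelian, $M_H/\fb M_H$ has a finite series of $\cE$-submodules whose factors are quotients of $M_H/I(B)M_H$.

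This last module maps onto $M_{H^*}$.
The kernel is a quotient of $H_1(B,P_H/M_H)$, which is a finitely generated abelian group by \eqref{cokernel}, because $H_1(B,I(Q/H))\cong H_2(B,\Z)$.
Finally, $\cT$ maps $I(B)P_H$ into $I(B)M_H$, and so $\cE$ acts trivially on the kernel.
\end{proof}

For $\zeta\in\fz$, we define
\[
\delta_\zeta=\zeta_J^2\prod_{S\subsetneq J}(\zeta_J-\zeta_S)\in C.
\]

\begin{lem}
\label{delta}
There is a large ideal $\fb$ such that $\fb^{(1)}\cdots\fb^{(j)}$ lies in the radical of the ideal of $C$ generated by all $\delta_\zeta$.
\end{lem}

\begin{proof}
Put $e=j2^j$.
Let $\fb$ be the product of $\fz$ and the finitely many maximal ideals of $\cZ$ of index at most $j2^e$.
Since $C$ is a Jacobson ring, it suffices to show that a maximal ideal $\fm$ containing all $\delta_\zeta$ contains some $\fb^{(l)}$.
Suppose not, and let $\chi_1,\ldots,\chi_j$ be the homomorphisms from $\cZ$ to the finite field $C/\fm$ given by the tensor factors.
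Then $\chi_l(\fz)=\chi_l(\cZ)$ has more than $j2^e$ elements for every $l$.

We can therefore choose $\zeta_0,\ldots,\zeta_e\in\fz$ successively so that no non-empty subsum lies in any $\ker\chi_l$.
Indeed, at each step we have to avoid at most $j2^e$ cosets of subgroups of $\fz$ of finite index greater than $j2^e$.
Since every $\delta_\zeta$ lies in $\fm$, the map
\[
D(\zeta)=\prod_{\varnothing\ne S\subseteq J}\Big(\prod_{l\in S}\chi_l(\zeta)-1\Big)
\]
vanishes at all these subsums.
It is polynomial of degree at most $e$, so it also vanishes at $0$.
But $D(0)=\pm 1$.
\end{proof}

We come to the main result of this section.

\begin{thm}
\label{relation}
For $l=1,\ldots,k$, let $H_l$ be a normal subgroup of $Q$ that has finite index in $Z_{i_l}$.
Then $M_{H_1}\otimes\cdots\otimes M_{H_k}$ is a Noetherian $\Z\cE$-module.
In particular, $M^{\otimes k}$ is a Noetherian $\Z\cE$-module.
\end{thm}

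\begin{proof}
We use induction on $\sum_l(\kappa+1-i_l)$.
If $k=0$ or all $i_l$ are equal to $\kappa$, then the module is a finitely generated abelian group.
Otherwise let $i<\kappa$ be the least of the $i_l$, and assume that it is attained exactly for $l=1,\ldots,j$.
The subgroup $H=H_1\cap\cdots\cap H_k$ has finite index in $Z_i$, and it is enough to consider
\[
Y=M_H^{\otimes j}\otimes W,
\qquad\text{where $W=M_{H_{j+1}}\otimes\cdots\otimes M_{H_k}$.}
\]
By induction, $W$ is Noetherian.
Since $Q_0$ is finitely generated and $Z_i/H$ is finite, the centre of $Q_0/H$ meets $Z_{i+1}/H$ in a subgroup of finite index.
So there is $A\trianglelefteq Q$ of finite index in $Z_{i+1}$ such that $[A,Q_0]\le H\le A$, and $A\le H_l$ for all $l>j$.
We use the preceding notation for this pair $H\le A$.

The ring $C$ acts on the first $j$ factors of $Y$ and commutes with $\cE$.
For $\zeta\in\fz$ and $l>j$, the map $\pi_\zeta$ is zero on $M_{H_l}$.
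Hence $1+\pi_\zeta$ acts on $Y$ as $(1+\zeta)^{\otimes j}$, and $C_0$ acts through $\Z\cE$.
By Lemma \ref{central} and (F2), it suffices to prove the maximal condition for subgroups invariant under both $C$ and $\cE$.
We refer to these simply as submodules.

Let $T\in\cT$, $\theta\in\cE$ and $\zeta\in\fz$.
For $S\subseteq J$, let $\Psi_S$ be the operator on $Y$ that acts as $T$ on the factors indexed by $S$, and as $\theta$ on all the other factors, including those of $W$.
For every $m\ge 1$, the element $\theta+\pi_\zeta^mT$ of $\cE$ acts on $Y$ as $\sum_S\zeta_S^m\Psi_S$.
We combine these operators using the coefficients of the polynomial $g(x)=x\prod_{S\subsetneq J}(x-\zeta_S)$, and find that
\begin{equation}
\label{top}
g(\zeta_J)\Psi_J=g(\zeta_J)\,(T^{\otimes j}\otimes\theta)
\end{equation}
preserves every submodule.

Now $Y$ is contained in $\widetilde Y=P_H^{\otimes j}\otimes W$, since all the factors are torsion-free.
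For a submodule $X$ of $Y$, put
\[
\widetilde X=\sum_{h,\theta}\,(h^{\otimes j}\otimes\theta)X,
\]
where $h$ runs over $\End_{\Z Q}(P_H)$, and $\theta\in\cE$ acts on $W$.
This group contains $X$ and is invariant under $C$.
If $u\in\widetilde X\cap Y$, then $\zeta_Ju=(\pi_\zeta^{\otimes j}\otimes 1)u$.
Every $\pi_\zeta h$ is induced by an element of $\cT$, and so $\zeta_Ju$ lies in the sum of the groups $(T^{\otimes j}\otimes\theta)X$.
As $\delta_\zeta=g(\zeta_J)\zeta_J$, it follows from \eqref{top} that
\begin{equation}
\label{sandwich}
\delta_\zeta\,(\widetilde X\cap Y)\subseteq X.
\end{equation}

Suppose that $X_1\le X_2\le\cdots$ is a chain of submodules that does not stabilize, and let $\delta=\delta_\zeta$.
We claim that, for some $N$, the chain $(X_r+\delta^NY)_r$ does not stabilize either.
By Theorem \ref{free} for the group $Q/H$, we may discard finitely many terms and assume that $\widetilde X_r=\widetilde X_1$ for all $r$.
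By the same theorem, the subgroups $\{u\in\widetilde Y\mid\delta^Nu\in\widetilde X_1\}$ stabilize as $N$ grows.
So for large $N$, if $y\in Y$ and $\delta^Ny\in X_r$, then $\delta^{N-1}y\in\widetilde X_1\cap Y$, and $\delta^Ny\in X_1$ by \eqref{sandwich}.
Thus $X_r\cap\delta^NY$ does not depend on $r$, and the claim follows from the modular law.

We apply the claim in turn to finitely many $\delta_\zeta$ that generate the ideal in Lemma \ref{delta}.
This gives a large ideal $\fb$ such that $Y/\fb^{(1)}\cdots\fb^{(j)}Y$ is not Noetherian.
However, since $\fb$ is finitely generated, this module has a finite series whose factors are quotients of the modules $Y/\fb^{(l)}Y$.
Each of the latter is obtained from $Y$ by replacing one factor $M_H$ with $M_H/\fb M_H$, and is therefore Noetherian by Lemma \ref{large} and the induction hypothesis.
This contradiction completes the proof.
\end{proof}

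By the theorem of Magnus and Witt (see \cite[Chapter 5]{MKS}), for every $k\ge 1$ there is a homomorphism
\[
\mu_k:\gamma_k(R)\longrightarrow M^{\otimes k}
\]
with kernel $\gamma_{k+1}(R)$, which is natural with respect to homomorphisms of free groups.

\begin{proof}[Proof of Theorem B]
Write the group as $F/V$, and choose $R\ge V$ such that $F/R$ is virtually nilpotent and $\gamma_{c+1}(R)\le V$ for some $c$.
The fully invariant subgroups of $F/V$ correspond to fully invariant, and hence stable, subgroups $U$ of $F$ containing $V$.
Along an ascending chain of these, the images $UR/R$ stabilize because $Q$ is polycyclic-by-finite.
For $k=1,\ldots,c$, the groups $\mu_k(U\cap\gamma_k(R))$ stabilize by Theorem \ref{relation}.
Hence the chain stabilizes.
\end{proof}

\section{\bf Residual finiteness}

We keep the notation $F$, $R$, $Q$, $Q_0$, $M$, $P$, $\cT$ and $\cE$ of the previous section.
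The diagonal actions of $Q$ and $\cE$ on $M^{\otimes k}$ commute.
Our first task is to control the simple sections of this module.
As is usual with polynomial functors, we pass to the highest non-zero difference (the top cross-effect of Eilenberg and Mac Lane), which is linear in each variable.

\begin{lem}
\label{simple}
Every simple section $S$ of the $\Z[Q\times\cE]$-module $M^{\otimes k}$ has a finite endomorphism ring.
\end{lem}

\begin{proof}
For $v\in S$, the map $T\mapsto(1+T)v$ from $\cT$ to $S$ is polynomial of degree at most $k$.
Let $e\ge 0$ be the largest degree that occurs as $v$ varies.
Then
\[
\partial v(T_1,\ldots,T_e)=\sum_{L\subseteq\{1,\ldots,e\}}(-1)^{e-|L|}\Big(1+T_0+\sum_{l\in L}T_l\Big)v
\]
is independent of $T_0\in\cT$ and additive in each $T_l$, and some $\partial v$ is non-zero.

The ring $\Omega=\End_{\Z Q}(P)^{\otimes e}\otimes\Z Q$ acts on the multi-additive maps $\cT^e\to S$.
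Its first $e$ factors act by right multiplication on the arguments, and the last one acts on the values.
Let $Y$ be the $\Omega$-module generated by all $\partial v$.
For $\theta\in\cE$ we have $(1+T)\theta=\theta+T\theta$, and so
\[
\partial(\theta v)(T_1,\ldots,T_e)=\partial v(T_1\theta,\ldots,T_e\theta).
\]
Also $\partial(qv)=q\,\partial v$ for $q\in Q$.
Since $S$ is simple, it follows that $Y$ is a non-zero cyclic $\Omega$-module.

Now $\Omega$ is a full matrix ring over $\Z[Q^{e+1}]$.
By (F1), $Y$ has a finite simple quotient.
If $\mathfrak{I}$ is the annihilator of this quotient, then $Y/\mathfrak{I}Y$ is finite and non-zero.
The division ring $\End(S)$ acts on $Y$ through the values, and commutes with $\Omega$.
Hence it acts on $Y/\mathfrak{I}Y$, and must be finite.
\end{proof}

The next theorem lowers the Hirsch length of $Q$ without losing a given element.

\begin{thm}
\label{descent}
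Let $A\trianglelefteq Q$ be contained in the centre of $Q_0$, and let $R_m$ be the preimage in $F$ of $A^m=\{a^m\mid a\in A\}$.
Let $V$ be a stable subgroup with $\gamma_{c+1}(R)\le V\le R$, and let $g\in R\smallsetminus V$.
Then $g\notin V\gamma_{c+1}(R_m)$ for some $m\ge 1$.
\end{thm}

\begin{proof}
We may enlarge $V$ so that it is maximal among the stable subgroups that are contained in $R$ and do not contain $g$.
Put $D_m=\gamma_{c+1}(R_m)$, which is a stable subgroup.
We show by reverse induction on $k=1,\ldots,c+1$ that
\begin{equation}
\label{claim}
D_m\cap\gamma_k(R)\le V\quad\text{for some $m$.}
\end{equation}
For $k=1$ this gives $VD_m\cap R=V$, as required.

The case $k=c+1$ is clear.
Let $k\le c$, assume that $D_m\cap\gamma_{k+1}(R)\le V$, and put $U=D_m\cap\gamma_k(R)$.
We may suppose that $U\not\le V$.
The groups $X=\mu_k(U)$ and $X_0=\mu_k(U\cap V)$ are $\Z[Q\times\cE]$-submodules of $M^{\otimes k}$.
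Since $U\cap\ker\mu_k\le V$, the map $\mu_k$ induces an isomorphism
\[
UV/V\cong X/X_0.
\]
By the maximality of $V$, every non-zero submodule of $X/X_0$ contains the image of $g$.
Thus $X/X_0$ has a simple essential submodule $S$.

We now use Lemma \ref{central} with $H=1$ and $j=k$.
The ring $C_0$ acts on $M^{\otimes k}$ through $\Z\cE$, and commutes with $Q$ and $\cE$.
By Lemma \ref{simple}, the annihilator $\fa$ of $S$ has finite index in $C_0$.
By Theorem \ref{relation} and (i) of Lemma \ref{AR}, a power of $\fa$ annihilates $X/X_0$.
We apply (ii) of that lemma twice, to suitable powers of $\fa$: first to the $\Z\cE$-modules $X\le M^{\otimes k}$, and then to the $(\Z Q)^{\otimes k}$-modules $M^{\otimes k}\le P^{\otimes k}$.
This gives an integer $N$ such that
\begin{equation}
\label{deep}
X\cap\fa^NP^{\otimes k}\subseteq X_0.
\end{equation}

The ring $(\Z A)^{\otimes k}$ is a finitely generated $C_0$-module, so $\fa^N$ generates an ideal of finite index in it.
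Hence there is a multiple $m'$ of $m$ such that this ideal contains $I(A^{m'})$ in each of the $k$ factors.
Consequently the kernel of the map $P^{\otimes k}\to(P_{A^{m'}})^{\otimes k}$ lies in $\fa^NP^{\otimes k}$.

Let $u\in D_{m'}\cap\gamma_k(R)$.
Then $u\in U$ and $u\in\gamma_{k+1}(R_{m'})$.
By naturality, $\mu_k(u)$ has trivial image in $(R_{m'}/[R_{m'},R_{m'}])^{\otimes k}$, and hence in $(P_{A^{m'}})^{\otimes k}$.
Now \eqref{deep} yields $\mu_k(u)\in X_0$, that is, $u\in V$.
This proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $G=F/V$ be the given group.
For a suitable $e$, the subgroup $G^e$ is metanilpotent and has finite index.
Taking a term of its lower central series, we find a fully invariant subgroup $R\ge V$ of $F$ such that $Q=F/R$ is virtually nilpotent and $\gamma_{c+1}(R)\le V$ for some $c$.
We argue by induction on the Hirsch length of $Q$.
If $Q$ is finite, then $G$ is finitely generated and virtually nilpotent, and so residually finite.

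Let $Q$ be infinite, and let $g\in F\smallsetminus V$.
We need a finite quotient of $G$ in which $g$ is non-trivial.
Since $Q$ is residually finite, we may assume that $g\in R$.
Take for $Q_0$ a torsion-free nilpotent subgroup of the form $Q^f$, with $f\ge 1$, and for $A$ the last non-trivial term of the lower central series of $Q_0$.
Then every $R_m$ is fully invariant in $F$, and $F/R_m$ has smaller Hirsch length than $Q$.
By Theorem \ref{descent}, $g$ lies outside the fully invariant subgroup $V_m=V\gamma_{c+1}(R_m)$ for some $m$.
The induction hypothesis, applied to $V_m\le R_m$, shows that $F/V_m$ is residually finite, and we are done.
\end{proof}

Finally, we deduce the two corollaries.

\begin{proof}[Proof of Corollary C]
The finitely generated groups in $\fN_c\fN_c\fL$ are virtually metanilpotent, so (i) follows from Theorem A.

Let $F$ have rank $n$.
The verbal subgroup $L=\fL(F)$ has finite index, and so it is generated by finitely many laws of $\fL$.
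Form all commutators of length $c+1$ in copies of these laws written in disjoint variables, and then do the same with the resulting words.
We get finitely many laws of $\fV$ whose verbal subgroup in $F$ is $\gamma_{c+1}(\gamma_{c+1}(L))$.
By Theorem B, we can add finitely many further laws of $\fV$ to obtain a set $\Sigma$ whose verbal subgroup is $\fV(F)$.
This is (ii).

The elements of $\fV(F)$ can be enumerated as consequences of $\Sigma$.
By Theorem A, the other elements of $F$ can be enumerated by running through the finite groups that satisfy $\Sigma$.
This solves the word problem in $F/\fV(F)$.
If $\fV$ is finitely based, the same $\Sigma$ serves for all $n$, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Corollary D]
There is a finitely generated subgroup $G_1$ with $G=G_1w^*(G)$.
Then $w(G)=w(G_1)$ and $|G_1:w^*(G_1)|$ divides $m$, so we may assume that $G$ is finitely generated.
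Let $\fV$ and $\fU$ be the varieties generated by $G$ and by $G/w^*(G)$, respectively.
Then $\fV$ is as in Corollary C, while $\fU$ is locally finite of exponent dividing $m$.
For every law $u$ of $\fU$, written in new variables, $G$ satisfies the laws
\[
w(x_1,\ldots,x_iu,\ldots,x_r)=w(x_1,\ldots,x_r).
\]
Hence $\fU(H)\le w^*(H)$ for every $H\in\fV$.

Let $p$ be a prime that does not divide $m$.
Suppose first that $H\in\fV$ is finite, and let $L$ be a minimal supplement to $\fU(H)$ in $H$.
Then $L\cap\fU(H)$ lies in the Frattini subgroup of $L$, and so $p$ does not divide $|L|$.
Since $w(H)=w(L)$, it does not divide $|w(H)|$ either.

Now let $H$ be a free group of finite rank of $\fV$ that maps onto $G$, and put $W=w(H)$.
Since $\fU(H)$ has finite index, $w$ takes only finitely many values in $H$.
So $W$ is finitely generated and centre-by-finite, and $W'$ is finite by Schur's Theorem.
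If $W$ is infinite or has order divisible by $p$, then $W/W^e$ is finite of order divisible by $p$ for some $e$.
The group $H/W^e$ is relatively free, and by Theorem A it has a finite quotient in which $W/W^e$ embeds.
This contradicts the previous paragraph.
Thus $W$ is finite of order dividing a power of $m$, and the same holds for its image $w(G)$.
\end{proof}

\end{document}
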